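# Jack characters on all permutations and positivity of Kronecker coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Jack polynomial does not vanish when its first power sum dominates the others by a constant times the extent of the Young diagram. We deduce an estimate for characters which holds for all permutations; for the symmetric groups it proves the conjecture of Moore and Russell. We also deduce that the Kronecker coefficient of three Young diagrams with $n$ boxes is positive whenever the product of their extents is at most a constant times $n^2$. This condition is optimal up to the constant. For balanced diagrams we find the asymptotics of each individual Kronecker coefficient.

## 1. Introduction

### 1.1. Characters of large Young diagrams…

Let $\mathbb Y_n$ be the set of Young diagrams with $n\ge1$ boxes. For $\lambda\in\mathbb Y_n$ let $f^\lambda$ be the dimension of the corresponding irreducible representation of $\mathfrak S(n)$, and let $\chi_\lambda$ be its character divided by $f^\lambda$. The *length* $\|\sigma\|$ of $\sigma\in\mathfrak S(n)$ is $n$ minus the number of its cycles. A diagram is *balanced* if it has at most $L\sqrt n$ rows and columns, where $L$ is fixed.

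Biane [Bia98] proved that for balanced diagrams and a *fixed* permutation, $\chi_\lambda(\sigma)=O(n^{-\|\sigma\|/2})$, and that $\chi_\lambda$ approximately factorizes over the cycles of $\sigma$. This factorization yields laws of large numbers and central limit theorems for random Young diagrams [Bia01, Śni06]. Dołęga and Śniady [DŚ19] extended these theorems to Jack characters.

### 1.2. …and their products

Fixed permutations detect only the global shape of a random diagram. The probability of an individual diagram involves all permutations at once. The basic example is the *Kronecker coefficient*, that is, the multiplicity of $\nu$ in the tensor product of $\lambda$ and $\mu$:
$$g(\lambda,\mu,\nu)=\frac{f^\lambda f^\mu f^\nu}{n!}\sum_{\sigma\in\mathfrak S(n)}\chi_\lambda(\sigma)\chi_\mu(\sigma)\chi_\nu(\sigma).\tag{1.1}$$
The cancellations in this sum can be exponentially large, so even optimal bounds on its terms do not decide whether it vanishes. In this paper we find a form of approximate factorization which is strong enough to evaluate it.

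### 1.3. Jack characters

We follow the notations of [DŚ19]. Let $\alpha>0$, $A=\sqrt\alpha$ and $\gamma=1/A-A$. For a partition $\pi$ with $\ell(\pi)$ parts and multiplicities $m_k$, set $\|\pi\|=|\pi|-\ell(\pi)$ and $z_\pi=\prod_k k^{m_k}m_k!$. The *irreducible Jack characters* are defined by the power-sum expansion of the Jack polynomials [Mac95, VI.10]:
$$J^{(\alpha)}_\lambda=\sum_{|\pi|=n}\alpha^{\|\pi\|/2}\,\frac{n!}{z_\pi}\,\chi_\lambda(\pi)\,p_\pi .$$
For $\alpha=1$ they are the characters from Section 1.1. We view them as class functions on $\mathfrak S(n)$, and we complete a partition with $|\pi|<n$ by parts equal to $1$. The *normalized character* is $\operatorname{Ch}_\pi(\lambda)=n^{\underline{|\pi|}}\chi_\lambda(\pi)$, where $n^{\underline k}=n(n-1)\cdots(n-k+1)$.

We define the *extent* of $\lambda\in\mathbb Y_n$ by
$$s(\lambda)=\max\big(A\lambda_1,\ \lambda_1'/A,\ \sqrt{\varkappa n}\big),\qquad \varkappa=\sqrt{1+\gamma^2},$$
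where $\lambda_1'$ is the number of rows. For $\alpha=1$ it is simply $\max(\lambda_1,\lambda_1')$. For any $\alpha$ we have $n\le s(\lambda)^2$ and $\varkappa\le\max(A,1/A)\le s(\lambda)$.

### 1.4. The first main result: characters on all permutations

**Theorem 1.1** (Character bound). *For all $\alpha>0$, $\lambda\in\mathbb Y_n$ and $\sigma\in\mathfrak S(n)$,*
$$|\chi_\lambda(\sigma)|\le\Big(\frac{5000\,s(\lambda)}{n}\Big)^{\|\sigma\|}.$$

For $\alpha=1$ and balanced diagrams this is the conjecture of Moore and Russell [MR06]. Rattan and Śniady [RŚ08] proved that conjecture for $\|\sigma\|=O(\sqrt n)$. Féray and Śniady [FŚ11] proved, for $\alpha=1$, the above bound with $s(\lambda)$ replaced by $\max(s(\lambda),\|\sigma\|)$. Teyssier [Tey25] improved their bound for large supports, and his estimate is sharp when the support is of order $n$. Bounds of a different kind, in terms of $f^\lambda$, are due to Larsen and Shalev [LS08].

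The next result extends Biane's factorization to a number of cycles proportional to $n$. It also shows that Theorem 1.1 is optimal up to the constant.

**Theorem 1.2** (Factorization). *For all $M\ge2$ and $\delta>0$ there is a constant $C$ with the following property. Let $\alpha>0$ and $\lambda\in\mathbb Y_n$. Let $\pi$ have $\ell\le n/C$ parts, and assume that each part $k$ satisfies $2\le k\le M$ and $|\operatorname{Ch}_k(\lambda)|\ge\delta n\,s(\lambda)^{k-1}$. Then*
$$\chi_\lambda(\pi)=e^{\vartheta}\prod_{i=1}^{\ell}\chi_\lambda(\pi_i)\qquad\text{for some real }\vartheta\text{ with }|\vartheta|\le C\ell^2/n .$$

We prove both theorems in Section 5.

### 1.5. The second main result: Kronecker coefficients

**Theorem 1.3** (Products of characters). *Let $\alpha>0$ and $\lambda^{(1)},\dots,\lambda^{(r)}\in\mathbb Y_n$. Set*
$$P(z)=\sum_{\sigma\in\mathfrak S(n)}z^{\|\sigma\|}\prod_{i=1}^r\chi_{\lambda^{(i)}}(\sigma),\qquad q=n\prod_{i=1}^r\frac{2^{16}s(\lambda^{(i)})}{n}.$$
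*Then $P$ has no zeros in the disc $|z|\le1/q$. In particular, $P(1)>0$ if $q\le1$. If $q\le\frac12$ and $\log P(z)=\sum_{j\ge1}c_jz^j$, then*
$$|\log P(1)-c_1-\dots-c_J|\le 2nq^{J+1}\qquad\text{for each }J\ge0 .$$

By (1.1), the case $\alpha=1$, $r=3$ gives the following.

**Corollary 1.4** (Kronecker coefficients). *Let $\alpha=1$ and $\lambda,\mu,\nu\in\mathbb Y_n$.*

*(a) If $s(\lambda)\,s(\mu)\,s(\nu)\le2^{-48}n^2$, then $g(\lambda,\mu,\nu)>0$.*

*(b) Uniformly over all triples of balanced diagrams, as $n\to\infty$,*
$$g(\lambda,\mu,\nu)=\frac{f^\lambda f^\mu f^\nu}{n!}\exp\Big(P_1+P_2-\tfrac12P_1^2+O(n^{-1/2})\Big),$$
*where $P_j=\sum_{\|\sigma\|=j}\chi_\lambda(\sigma)\chi_\mu(\sigma)\chi_\nu(\sigma)$.*

The condition in (a) is optimal up to the constant. Indeed, let $n=a^2(a^2+1)$, let $\lambda=\mu$ be the rectangle with $a$ rows, and let $\nu$ be the rectangle with $a^2+1$ rows. Then $g(\lambda,\mu,\nu)=0$ because $\nu_1'>\lambda_1'\mu_1'$, while the product of the extents is $(1+a^{-2})n^2$.

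Positivity has been much studied for tensor squares of staircases, in connection with the Saxl conjecture [PPV16]. Luo and Sellke [LuS17] showed that such a square contains almost all irreducible representations. By (a), the tensor product of *any* two balanced diagrams contains *every* $\nu$ with $s(\nu)\le2^{-48}L^{-2}n$. The order of magnitude of the largest Kronecker coefficient was determined in [PPY19]. To our knowledge, neither the criterion (a) nor an asymptotic formula for arbitrary balanced triples was known.

### 1.6. Random Young diagrams

As in [DŚ19], a class function $\chi$ with $\chi(\mathrm{id})=1$ defines weights of total mass $1$ by $\chi=\sum_\nu\mathbb P_\chi(\nu)\chi_\nu$. The indicator of the identity gives the Jack–Plancherel measure $\mathbb P_{\mathrm{reg}}$.

**Corollary 1.5.** *Let $\alpha>0$, let $s(\lambda),s(\mu)\le L\sqrt n$, and set $\chi=\chi_\lambda\chi_\mu$. Then*
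$$\sum_{\nu\in\mathbb Y_n}\frac{(\mathbb P_\chi(\nu)-\mathbb P_{\mathrm{reg}}(\nu))^2}{\mathbb P_{\mathrm{reg}}(\nu)}=\exp\Big(\binom n2\chi(2)^2\Big)-1+O_L(1/n).$$

For $\alpha=1$, the measure $\mathbb P_\chi$ is the law of a random irreducible component of $\lambda\otimes\mu$. If $\lambda$ is self-conjugate, then $\chi(2)=0$. In this case $\mathbb P_\chi$ is within $O(n^{-1/2})$ of the Plancherel measure in total variation. Hence its longest rows obey the Tracy–Widom law, and its local statistics in the bulk are given by the discrete sine process [BDJ99, BOO00].

We prove Theorem 1.3 and its corollaries in Section 6.

### 1.7. Example

Let $\alpha=1$. In terms of the contents $c$ of the boxes,
$$\operatorname{Ch}_2=2\sum c,\qquad \operatorname{Ch}_3=3\sum c^2-3\binom n2,\qquad \operatorname{Ch}_{2,2}=\operatorname{Ch}_2^2-4\operatorname{Ch}_3-2n(n-1).$$
For a square $\square$ and a staircase $\triangle$ we get $\chi(2)=0$ and $\chi(2,2)=O(n^{-2})$, while $\chi_\square(3)=-\frac1{n-2}$ and $\chi_\triangle(3)=-\frac1{2(n-2)}$. There are $n^{\underline3}/3$ cycles of length three, so
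$$g(\square,\square,\square)\sim e^{-1/3}\,\frac{(f^\square)^3}{n!},\qquad g(\triangle,\triangle,\triangle)\sim e^{-1/24}\,\frac{(f^\triangle)^3}{n!}.$$

### 1.8. Content of the paper

Section 2 states the key tool, a zero-free region for Jack polynomials, and Section 3 proves it. Section 4 contains technical results on zeros of polynomials. Sections 5 and 6 contain the proofs of the main results.

We have not optimized the numerical constants. In the double scaling limit of [DŚ19] the term $\sqrt{\varkappa n}$ can dominate $s(\lambda)$; our statements remain true there, but we do not claim that they are sharp.

## 2. A zero-free region for Jack polynomials

### 2.1. The generating polynomial

For $\lambda\in\mathbb Y_n$ let
$$Z_\lambda(x_1,x_2,\dots)=\sum_{\sigma\in\mathfrak S(n)}\chi_\lambda(\sigma)\prod_{c\text{ cycle of }\sigma}x_{|c|}=A^{-n}J^{(\alpha)}_\lambda\big|_{p_k=Ax_k},$$
and let $Z_\emptyset=1$. This polynomial is homogeneous of degree $n$ if $\deg x_k=k$. Set $a_k=k\,\partial/\partial x_k$. If all parts of $\pi$ are at least $2$, then the coefficient of $x_1^{n-|\pi|}x_\pi$ in $Z_\lambda$ equals $\operatorname{Ch}_\pi(\lambda)/z_\pi$. Equivalently,
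$$\operatorname{Ch}_\pi(\lambda)=(a_{\pi_1}\cdots a_{\pi_\ell}Z_\lambda)(1,0,0,\dots).\tag{2.1}$$

### 2.2. The key tool

**Theorem 2.1** (The key tool). *Let $\alpha>0$, $\lambda\in\mathbb Y_n$ and $t\in\mathbb C^n$. Assume that*
$$R:=|t_1|-\sum_{k=2}^n|t_k|\ \ge\ 32\,s(\lambda).$$
*Then $Z_\lambda(t)\ne0$, and $|(a_kZ_\lambda)(t)|\le\frac{5n}{R}\,|Z_\lambda(t)|$ for every $k$.*

We shall also use it in the following form.

**Corollary 2.2.** *Let $T=64s(\lambda)$. On the set where $t_1=1$ and $\sum_{k\ge2}|t_k|T^{k-1}\le\frac12$, we have $Z_\lambda(t)\neq0$ and $|\log Z_\lambda(t)|\le3n$.*

*Proof.* Apply Theorem 2.1 to $(T^kt_k)_k$, for which $R\ge T/2$. Integrate the bound on the logarithmic derivatives along the segment starting at $(T,0,0,\dots)$. $\square$

### 2.3. Approximate factorization with uniform constants

The main algebraic input of [DŚ19] is a degree bound from [Śni16] for the conditional cumulants $\kappa_\bullet$ between the disjoint and the pointwise product. By (2.1), for $k_1,\dots,k_\ell\ge2$ these cumulants are
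$$\kappa_\bullet(\operatorname{Ch}_{k_1},\dots,\operatorname{Ch}_{k_\ell})(\lambda)=(a_{k_1}\cdots a_{k_\ell}\log Z_\lambda)(1,0,0,\dots).$$
A degree bound gives no control over the dependence on $\ell$ and the $k_i$. Theorem 2.1 provides this control.

**Corollary 2.3.** *With $d=\sum_i(k_i-1)$, the above cumulant is bounded in absolute value by $(\ell-1)!\;n\,(1280\,s(\lambda))^{d}$.*

*Proof.* Let $T=64s(\lambda)$. We have $|a_{k_1}\log Z_\lambda|\le10n/T$ within $\ell^1$-distance $T/2$ of $(T,0,\dots)$. Apply the Cauchy inequality with radius $T/(2\ell-2)$ to each of the other $\ell-1$ derivatives. By homogeneity the cumulant is at most $10nT^{d}(2\ell-2)^{\ell-1}\prod_i k_i$. Finally, $10(2\ell-2)^{\ell-1}\le10^\ell(\ell-1)!$, $\ \ell\le d$, and $\prod_i k_i\le2^d$. $\square$

## 3. Proof of Theorem 2.1

We write $s=s(\lambda)$ and set $t_k=0$ for $k>n$. We shall show that a suitable translate of $Z_\lambda$ is close, in the Fock space, to the vector which represents evaluation at a point.

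### 3.1. The Lax operator

Equip $\Lambda=\mathbb C[x_1,x_2,\dots]$ with the scalar product for which the monomials are orthogonal and $\|x_\pi\|^2=z_\pi$. Then $a_k$ is the adjoint of multiplication by $x_k$, and the polynomials $Z_\kappa$ form an orthogonal basis.

Let $\mathcal H$ be the Hilbert space completion of $\Lambda[w]=\bigoplus_jw^j\Lambda$. Let $S$ be multiplication by $w$, so that $S^*$ is the backward shift. Let $\Pi=1-SS^*$ be the projection on the constant term in $w$. The *Lax operator* is
$$\mathcal L=\sum_{k\ge1}\big(x_kS^{*k}+a_kS^k\big)-\gamma\,w\partial_w .$$
It preserves the degree if $\deg w=1$. Thus it is a direct sum of Hermitian matrices and defines a self-adjoint operator on $\mathcal H$. Directly from the definition,
$$[a_k,\mathcal L]=kS^{*k},\qquad S^*\mathcal L=(\mathcal L-\gamma)S^*+S^*\mathcal L\,\Pi .\tag{3.1}$$

Draw a diagram $\kappa$ in the Russian convention with boxes of width $A$ and height $1/A$. Let $\xi_0,\dots,\xi_m$ be the local minima of its profile and $y_1,\dots,y_m$ the local maxima. They lie in $[-\kappa_1'/A,\,A\kappa_1]$. The function
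$$G_\kappa(u)=\frac{\prod_i(u-y_i)}{\prod_i(u-\xi_i)}$$
is the Cauchy transform of Kerov's transition measure [Ker00]. This probability measure has its atoms exactly at the $\xi_i$, mean $0$ and variance $|\kappa|$. Consequently $1/G_\lambda(u)=u-B(u)$, where $B$ is the Cauchy transform of a positive measure of mass $n$ on $[-s,s]$. In particular,
$$|B(u)|\le n/s\qquad\text{on the circle }\Gamma=\{|u|=2s\}.\tag{3.2}$$

We use the following result of Nazarov and Sklyanin. This formulation, and its use in asymptotic problems, can be found in [Mol23, CDM23, MM23].

**Theorem 3.1** ([NS13]). *For each diagram $\kappa$ we have $\Pi(u-\mathcal L)^{-1}Z_\kappa=G_\kappa(u)Z_\kappa$.*

### 3.2. An invariant subspace

Let $\mathcal K_\kappa=\mathbb C[\mathcal L]Z_\kappa$ and $\mathcal H_\lambda=\sum_{\kappa\subseteq\lambda}\mathcal K_\kappa$. The spaces $\mathcal K_\kappa$ were studied by Mickler and Moll [MM23]. We include a proof of the facts that we need.

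**Lemma 3.2.** *The spectrum of $\mathcal L$ on $\mathcal H_\lambda$ lies in $[-s,s]$, and $\mathcal H_\lambda$ is invariant under all $a_k$.*

*Proof.* By Theorem 3.1 the spaces $\mathcal K_\kappa$ are mutually orthogonal, and the spectral measure of $Z_\kappa$ is proportional to the transition measure of $\kappa$. This gives the first claim.

It also shows that $\dim\mathcal K_\kappa$ exceeds by one the number of distinct parts of $\kappa$. Therefore $\sum_{|\kappa|=m}\dim\mathcal K_\kappa=\sum_{j=0}^m|\mathbb Y_{m-j}|$, which is the dimension of the degree $m$ part of $\Lambda[w]$. Thus $\Lambda[w]=\bigoplus_\kappa\mathcal K_\kappa$. Writing $\Lambda_\nu=\operatorname{span}\{Z_\kappa:\kappa\subseteq\nu\}$, we obtain
$$\mathcal H_\nu=\{h\in\Lambda[w]:\ \Pi\mathcal L^mh\in\Lambda_\nu\text{ for all }m\ge0\}.\tag{3.3}$$
By the Pieri rule, $\Lambda_\nu$ is invariant under all $a_k$.

Fix $\nu$ and set $h=S^*\mathcal LZ_\nu$. The second relation in (3.1) and Theorem 3.1 give
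$$S^*(u-\mathcal L)^{-1}Z_\nu=G_\nu(u)\,(u+\gamma-\mathcal L)^{-1}h .\tag{3.4}$$
Together with the first relation in (3.1), this implies
$$G_\nu(u)\,\Pi(u-\mathcal L)^{-1}(u+\gamma-\mathcal L)^{-1}h=\Pi\,[a_1,(u-\mathcal L)^{-1}]Z_\nu\in\Lambda_\nu .$$
The coefficient of $u^{-m-2}$ in $(u-\mathcal L)^{-1}(u+\gamma-\mathcal L)^{-1}$ is a polynomial in $\mathcal L$ of degree exactly $m$. Hence $h\in\mathcal H_\nu$ by (3.3), and $S^*\mathcal K_\nu\subseteq\mathcal H_\nu$ by (3.4). So $\mathcal H_\lambda$ is invariant under $S^*$. Finally, for $\nu\subseteq\lambda$,
$$a_k\mathcal L^mZ_\nu=\mathcal L^ma_kZ_\nu+k\sum_{i+j=m-1}\mathcal L^iS^{*k}\mathcal L^jZ_\nu\in\mathcal H_\lambda .\qquad\square$$

### 3.3. The scalar problem

We first solve a simpler problem, in which the operators $a_k$ are replaced by numbers $b_k$. Let $W$ be the Banach algebra of power series $\phi=\sum_j\phi_jw^j$ with the norm $\|\phi\|_W=\sum_j(1+j)|\phi_j|$. On $W$ we have $\|S\|\le2$ and $\|S^*\|\le1$. For a sequence $(t_k)$ we write $t(S^*)=\sum_{k\geq1}t_kS^{*k}$. Set
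$$\rho=\frac{4n}{sR}\le\frac18 .$$

**Lemma 3.3.** *There is a continuous function $\eta\colon\Gamma\to W$, whose values have zero constant term and norm at most $\rho$, such that*
$$\phi(u)=1+\eta(u)\qquad\text{and}\qquad b=\sum_{k\ge1}b_kw^k=\frac1{2\pi i}\oint_\Gamma\eta(u)\,du$$
*satisfy*
$$\big(u-t(S^*)-b\big)\phi(u)=u-B(u)\qquad\text{for }u\in\Gamma.\tag{3.5}$$
*Moreover, $\|b\|_W\le8n/R\le s/4$.*

*Proof.* Write $t(S^*)=\tau S^*$ with $\tau=t_1+t_2S^*+\cdots$. The Neumann series shows that $\|\tau^{-1}\|\le1/R$. It suffices to find a fixed point of the map
$$\eta\longmapsto S\tau^{-1}\big[B(u)+u\,\eta(u)-b\,(1+\eta(u))\big],$$
where $b$ is the above integral of $\eta$. On the ball $\sup_\Gamma\|\eta\|_W\le\rho$ we have $\|b\|_W\le2s\rho=8n/R$. By (3.2), the norm of the image is at most
$$\frac2R\Big(\frac ns+2s\rho(2+\rho)\Big)\le\frac\rho2+\frac{17}{64}\rho\le\rho .$$
The Lipschitz constant is at most $\frac{4s}R(2+2\rho)<1$, so the Banach fixed point theorem applies. $\square$

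### 3.4. Comparison with the scalar problem

Set $t_k'=t_k-\overline{b_k}$, and let $\Theta=\exp\big(\sum_kt_k'a_k/k\big)$ be the translation $x\mapsto x+t'$. It preserves $\mathcal H_\lambda$ by Lemma 3.2, and $\Theta\mathcal L=(\mathcal L+t'(S^*))\Theta$. Define
$$\Phi=\frac{\Theta Z_\lambda}{\|\Theta Z_\lambda\|},\qquad X(u)=\frac{u-B(u)}{\|\Theta Z_\lambda\|}\ \Theta(u-\mathcal L)^{-1}Z_\lambda\quad(u\in\Gamma).$$
Both belong to $\mathcal H_\lambda$, and
$$\big(u-\mathcal L-t'(S^*)\big)X(u)=(u-B(u))\Phi,\qquad \Pi X(u)=\Phi,\qquad\frac1{2\pi i}\oint_\Gamma X(u)\,du=\mathcal L\Phi.\tag{3.6}$$
The second identity is Theorem 3.1. The third follows by expanding at $u=\infty$, since $B(u)=O(1/u)$ and $S^*\Phi=0$.

**Lemma 3.4.** *Let $v^2=\sum_{k\ge1}\|(a_k-b_k)\Phi\|^2$. Then $v\le31\varkappa n/R^2$.*

*Proof.* *Step 1: the error operator.* Let $K=\sum_k(b_kS^k+\overline{b_k}S^{*k})$. On $W$ its norm is at most $2\|b\|_W\le s/2$. For a polynomial $\psi\in W$ define
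$$E\psi=\mathcal L(\psi\Phi)-(K\psi)\Phi\in\mathcal H .$$
Explicitly,
$$Ew^j=\sum_{k=1}^jw^{j-k}(x_k-\overline{b_k})\Phi+\sum_{k\ge1}w^{j+k}(a_k-b_k)\Phi-\gamma jw^j\Phi .$$
The summands are orthogonal. Since $[a_k,x_k]=k$, we have $\|(x_k-\overline{b_k})\Phi\|^2=\|(a_k-b_k)\Phi\|^2+k$. Hence $\|E1\|=v$ and $\|Ew^j\|^2\le2v^2+\varkappa^2j^2$. It follows that $E$ extends to $W$ with
$$\|E\|\le v+\varkappa .$$
As $\mathcal L$ is closed, $\psi\Phi$ lies in its domain for every $\psi\in W$.

*Step 2: the spectrum outside $[-s,s]$.* Let $Q$ be the spectral projection of $\mathcal L$ for $\mathbb R\setminus[-s,s]$. The map $D\psi=Q\mathcal L(\psi\Phi)$ is bounded from $W$ to $\mathcal H$, and $\|Q(\psi\Phi)\|\le\|D\psi\|/s$. From $D\psi=Q((K\psi)\Phi)+QE\psi$ we get $\|D\|\le\frac12\|D\|+\|E\|$. Thus
$$\|D\|\le2(v+\varkappa).$$

*Step 3: the difference of the two solutions.* Let $Y(u)=X(u)-\phi(u)\Phi$. Note that $K+t'(S^*)=b+t(S^*)$. So (3.5) and (3.6) give
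$$\big(u-\mathcal L-t'(S^*)\big)Y(u)=E\phi(u),\qquad\Pi Y(u)=0,\qquad\frac1{2\pi i}\oint_\Gamma Y(u)\,du=E1.\tag{3.7}$$

Since $\Pi Y=0$, we have $\|S^*Y\|=\|Y\|$. Therefore
$$\|t'(S^*)Y\|\ge\Big(|t_1'|-\sum_{k\ge2}|t_k'|\Big)\|Y\|\ge(R-s/4)\|Y\| .$$
By Lemma 3.2, $Q$ annihilates $\mathcal H_\lambda$. Hence $Q\mathcal LY=-D\eta$, and
$$\|\mathcal LY\|\le s\|Y\|+2(v+\varkappa)\rho .$$
Also $\|E\phi\|\le v+(v+\varkappa)\rho$. We insert these three estimates in the first identity of (3.7). Since $|u|=2s$ and $R-\frac{13}4s\ge\frac78R$, we obtain
$$\tfrac78R\,\|Y(u)\|\le v+3(v+\varkappa)\rho .$$

The last identity of (3.7) gives $v\le2s\sup_\Gamma\|Y\|$. Thus
$$v\le\frac{16s}{7R}\big((1+3\rho)v+3\varkappa\rho\big)\le\frac v{10}+\frac{192}7\cdot\frac{\varkappa n}{R^2},$$
which implies the claim. $\square$

### 3.5. Back to the values of $Z_\lambda$

On functions of $x_1,\dots,x_n$, our norm is the $L^2$ norm with respect to independent complex Gaussian variables with $\mathbb E|x_k|^2=k$. Hence
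$$F(x)\longmapsto\exp\Big(-\sum_{k\le n}\frac{b_kx_k+|b_k|^2/2}{k}\Big)F(x+\overline b)$$
is an isometry. Let $\Psi$ be the image of $\Phi$. The image of $(a_k-b_k)\Phi$ is then $a_k\Psi$.

Let $\Psi_d$ be the homogeneous components of $\Psi$. We have
$$1-|\Psi(0)|^2\le\sum_dd\,\|\Psi_d\|^2=\sum_{k\le n}\|a_k\Psi\|^2\le v^2 .$$
As $\varkappa n\le s^2$, Lemma 3.4 gives $v<1/32$, so $\Psi(0)\ne0$. But $\Psi(0)$ is a nonzero multiple of $Z_\lambda(\overline b+t')=Z_\lambda(t)$. This proves that $Z_\lambda(t)\neq0$.

Moreover, for $k\le n$,
$$\Big|\frac{(a_kZ_\lambda)(t)}{Z_\lambda(t)}-b_k\Big|=\Big|\frac{(a_k\Psi)(0)}{\Psi(0)}\Big|\le\frac v{\sqrt{1-v^2}}\le\frac{32\varkappa n}{R^2}\le\frac nR,$$
where we used $\varkappa\le s$. Since $|b_k|\le\frac12\|b\|_W\le4n/R$, Theorem 2.1 follows. $\square$

## 4. Technical results

### 4.1. Composition of polynomials without zeros

We use the Grace–Walsh–Szegő theorem [RS02, Chapter 3] in the following form. Let $p(\zeta_1,\dots,\zeta_n)$ be symmetric and affine in each variable, and let $\Delta$ be a closed disc. If $p(\zeta,\dots,\zeta)\ne0$ for all $\zeta\in\Delta$, then $p$ has no zeros in $\Delta^n$.

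Let $I$ be a finite set which does not contain $0$. For $m\in\mathbb N^I$ write $\ell(m)=\sum_jm_j$ and $\binom nm=n^{\underline{\ell(m)}}/\prod_jm_j!$. For polynomials $F=\sum F_mt^m$ and $G=\sum G_mt^m$ on $\mathbb C^I$ of total degree at most $n$, set
$$F*G=\sum_m\binom nm^{-1}F_mG_m\,t^m .$$
The next lemma combines Hörmander's polarization argument [Hör54] with Asano contractions [Asa70].

**Lemma 4.1.** *If $F$ has no zeros for $|t_j|\le f_j$ $(j\in I)$ and $G$ has no zeros for $|t_j|\le g_j$ $(j\in I)$, then $F*G$ has no zeros for $\sum_j|t_j|/(f_jg_j)\le1$.*

*Proof.* After rescaling we may assume $f_j=g_j=1$. Then $F$ and $G$ have no zeros in the closed Euclidean unit ball $\mathbb B$.

Let $\widehat F$ be the polarization of $F$. It is the symmetric function of $n$ points of $\mathbb C^I$ which is affine in each point and equals $F$ on the diagonal. With the convention $x_0=1$,
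$$\widehat F(x^{(1)},\dots,x^{(n)})=\sum_{J\in(\{0\}\cup I)^n}\binom n{m(J)}^{-1}F_{m(J)}\prod_ix^{(i)}_{J_i},$$
where $m(J)_j$ is the number of entries of $J$ equal to $j$.

We claim that $\widehat F$ has no zeros in $\mathbb B^n$. The complex line through two distinct points $x,y\in\mathbb B$ meets $\mathbb B$ in a disc. By the Grace–Walsh–Szegő theorem on this line, $\widehat F(y,x,\dots,x)\ne0$; for $x=y$ this holds by assumption. For fixed $y$, this expression is a polynomial in $x$ of degree at most $n-1$, with polarization $\widehat F(y,\cdot)$. The claim follows by induction on $n$. The same claim holds for $\widehat G$.

Now let $\beta(x,y)=\sum_{j,k\in\{0\}\cup I}\beta_{jk}x_jy_k$ have no zeros in $\mathbb B\times\mathbb B$, and let $e_j$ be the coordinate vectors. For $j\in I$, the polynomial $\beta(\zeta e_j,\zeta e_j)$ has no zeros for $|\zeta|\le1$. Its leading coefficient is $\beta_{jj}$, so $|\beta_{jj}|<|\beta_{00}|$. Hence the contraction $\beta_{00}+\sum_{j\in I}\beta_{jj}z_j$ has no zeros for $\sum_j|z_j|\le1$.

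Apply this contraction to $\widehat F(x^{(1)},\dots,x^{(n)})\,\widehat G(y^{(1)},\dots,y^{(n)})$, successively in each pair $(x^{(i)},y^{(i)})$, keeping the other variables fixed in their domains. Then set all the new variables equal to $t$. The result is $F*G$. $\square$

### 4.2. Two multipliers

**Lemma 4.2.** *Let $p(\zeta)=\sum_{k\le n}p_k\zeta^k$ have no zeros for $|\zeta|\le1$. Then*

*(a) $\sum_kn^{\underline k}\,p_k\zeta^k$ has no zeros for $|\zeta|\le1/(4n)$;*

*(b) $\sum_kp_k\zeta^k/n^{\underline k}$ has no zeros for $|\zeta|\le n/4$.*

*Proof.* By Lemma 4.1 in one variable, which is Szegő's composition theorem, it suffices to treat $p_k=\binom nk$, that is, to check that the two resulting polynomials have no zeros in the stated discs.

In (a) we get $n!\,\zeta^nL_n(-1/\zeta)$, and the zeros of the Laguerre polynomial $L_n$ lie in $(0,4n)$.

In (b) we get $\sum_{k\le n}\zeta^k/k!$. For $|\zeta|\le n/4$ this differs from $e^\zeta$ by at most $\frac13(n/4)^n/n!<(e/4)^n<e^{-n/4}\le|e^\zeta|$. $\square$

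## 5. Characters. Proof of Theorems 1.1 and 1.2

We write $s=s(\lambda)$.

### 5.1. Proof of Theorem 1.1

We may assume $\sigma\neq\mathrm{id}$. Let $\pi$ be the cycle type of $\sigma$ without its fixed points, with $\ell$ parts and multiplicities $m_k$. Consider the torus
$$t_1=T:=36s,\qquad|t_k|=\frac{Tkm_k}{10n}\quad(k\ge2).$$
On the segment from $(T,0,\dots)$ to any point of this torus we have $R\ge0.9\,T\ge32s$. By Theorem 2.1,
$$|Z_\lambda(t)|\le T^n\exp\Big(\sum_{k\geq 2}\frac{5n\,|t_k|}{0.9\,Tk}\Big)=T^ne^{5\ell/9}.$$
The Cauchy inequality for the coefficient of $x_\pi$, together with $z_\pi\le\prod_k(km_k)^{m_k}$, gives
$$|\operatorname{Ch}_\pi(\lambda)|\le(36s)^{\|\pi\|}(18n)^{\ell}.$$
Finally, $n^{\underline{|\pi|}}\ge(n/e)^{|\pi|}$, $\ \ell\le\|\pi\|=\|\sigma\|$, and $36\cdot18\,e^2<5000$. $\square$

### 5.2. Proof of Theorem 1.2

The implied constants depend only on $M$ and $\delta$. Let $I$ be the set of parts of $\pi$. Define $F(y)=\log Z_\lambda(t)$, where $t_1=1$, $t_k=ky_k/\operatorname{Ch}_k(\lambda)$ for $k\in I$, and all other $t_k$ vanish. By (2.1),
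$$F(0)=0,\qquad\partial_kF(0)=1,\qquad \Omega:=\Big(\prod_{k\in I}\partial_k^{m_k}\Big)e^F(0)=\frac{\operatorname{Ch}_\pi(\lambda)}{\prod_i\operatorname{Ch}_{\pi_i}(\lambda)} .$$
By Corollary 2.2, $F$ is holomorphic and $|F|\le3n$ for $\|y\|_\infty\le2cn$, where $c=c(M,\delta)>0$. Hence its second derivatives are $O(1/n)$ for $\|y\|_\infty\le cn$.

If $\ell/n$ is small enough, the map $y\mapsto(m_k/\partial_kF(y))_k$ is a contraction of the real cube $\|y\|_\infty\le2\ell$. Its fixed point $y$ satisfies $y_k\partial_kF(y)=m_k$ and $y_k=m_k(1+O(\ell/n))$. Taylor's formula at this point and the Cauchy–Schwarz inequality give
$$F\big((y_ke^{i\varphi_k})_k\big)=F(y)+\sum_km_k(e^{i\varphi_k}-1)+\mathcal R,\qquad|\mathcal R|=O(\ell/n)\,\Sigma,$$
where $\Sigma=\sum_km_k(1-\cos\varphi_k)$. By the Cauchy formula,
$$\Omega=e^{F(y)}\prod_k\frac{m_k!}{y_k^{m_k}}\int_{[-\pi,\pi]^I}e^{\sum_km_k(e^{i\varphi_k}-1-i\varphi_k)}\,e^{\mathcal R}\prod_k\frac{d\varphi_k}{2\pi}.$$

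Without the factor $e^{\mathcal R}$, the integral equals $\prod_km_k^{m_k}e^{-m_k}/m_k!$, which is comparable to $\prod_km_k^{-1/2}$. For small $\ell/n$, that factor changes the integral by at most
$$\int e^{-\Sigma}|\mathcal R|e^{|\mathcal R|}\,d\varphi=O(\ell/n)\int e^{-\Sigma/2}\,d\varphi=O(\ell/n)\prod_km_k^{-1/2}.$$
Since $F(y)=\ell+O(\ell^2/n)$, we obtain
$$\Omega=e^{F(y)-\ell}\prod_k(m_k/y_k)^{m_k}\,\big(1+O(\ell/n)\big)=e^{O(\ell^2/n)} .$$
It remains to note that $\Omega$ is real and that $n^{\underline{|\pi|}}=e^{O(\ell^2/n)}\prod_in^{\underline{\pi_i}}$. $\square$

## 6. Kronecker coefficients. Proof of Theorem 1.3

### 6.1. Multiplication by a character

We say that a class function $f$ on $\mathfrak S(n)$ is *$\varrho$-regular* if
$$Z_f(t_2,\dots,t_n)=\sum_\sigma f(\sigma)\prod_{c\text{ cycle of }\sigma}t_{|c|}\qquad(t_1=1)$$
has no zeros in the polydisc $|t_j|\le\varrho^{j-1}$. Since $\sum_{j\ge2}3^{1-j}=\frac12$, Corollary 2.2 shows that $\chi_\lambda$ is $\varrho_0$-regular for $\varrho_0=1/(192\,s(\lambda))$.

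**Proposition 6.1.** *If $f$ is $\varrho$-regular and $\lambda\in\mathbb Y_n$, then $f\chi_\lambda$ is $\dfrac{\varrho\,n}{2^{16}s(\lambda)}$-regular.*

*Proof.* Index cycle types by $m=(m_2,\dots,m_n)$, and write $|m|=\sum_jjm_j$ for the size of the support. The coefficient of $t^m$ in $Z_f$ is
$$F_m=\frac{n^{\underline{|m|}}\,f(m)}{\prod_jj^{m_j}m_j!}.$$
Therefore
$$Z_f*Z_{\chi_\lambda}=\sum_{|m|\le n}F_m\,\chi_\lambda(m)\,\frac{n^{\underline{|m|}}}{n^{\underline{\ell(m)}}\prod_jj^{m_j}}\;t^m .$$
By Lemma 4.1, this polynomial has no zeros for $|t_j|\le(\varrho\varrho_0/2)^{j-1}$. We remove the three unwanted factors one at a time.

1. For fixed $t$ in this polydisc, substitute $t_j\mapsto\zeta t_j$ and apply Lemma 4.2(a). This multiplies the coefficients by $n^{\underline{\ell(m)}}$. The new polynomial has no zeros for $|t_j|\le\frac1{4n}(\varrho\varrho_0/2)^{j-1}$.

2. For fixed $t$ in the new polydisc, substitute $t_j\mapsto\zeta^jt_j$. The degree in $\zeta$ is at most $n$, so Lemma 4.2(b) applies. This divides the coefficients by $n^{\underline{|m|}}$. The new polynomial has no zeros for $|t_j|\le\frac1{16}(n\varrho\varrho_0/8)^{j-1}$.

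3. Substitute $t_j\mapsto jt_j$. The result is $Z_{f\chi_\lambda}$. As $16j\le32^{j-1}$ for $j\geq2$, it has no zeros for $|t_j|\le(n\varrho\varrho_0/256)^{j-1}$.

Since $256\cdot192<2^{16}$, the proof is complete. $\square$

### 6.2. Proof of Theorem 1.3

The character $\chi_{\lambda^{(1)}}$ is $1/(2^{16}s(\lambda^{(1)}))$-regular. Applying Proposition 6.1 $r-1$ times shows that $\prod_i\chi_{\lambda^{(i)}}$ is $1/q$-regular. The substitution $t_j=z^{j-1}$ turns its generating polynomial into $P(z)$. So $P$ has no zeros for $|z|\le1/q$.

The polynomial $P$ is real and $P(0)=1$. Hence $P>0$ on $[0,1]$ if $q\le1$.

Since $\deg P<n$, we can write $P(z)=\prod_i(1-\zeta_iz)$ with fewer than $n$ factors and $|\zeta_i|<q$. Thus $|c_j|\le nq^j/j$. Summing over $j>J$ gives the last claim. $\square$

### 6.3. Proof of Corollary 1.4

For $r=3$ we have $q=2^{48}s(\lambda)s(\mu)s(\nu)/n^2$, so (a) follows from (1.1). For balanced diagrams $q=O(n^{-1/2})$. Taking $J=2$, and noting that $c_1=P_1$ and $c_2=P_2-\frac12P_1^2$, we obtain (b). $\square$

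### 6.4. Proof of Corollary 1.5

We have $\langle Z_\kappa,Z_\nu\rangle=n!\sum_\sigma\chi_\kappa(\sigma)\chi_\nu(\sigma)$, so the $\chi_\nu$ form an orthogonal basis of the class functions on $\mathfrak S(n)$. In particular $\mathbb P_{\mathrm{reg}}(\nu)=1/\sum_\sigma\chi_\nu(\sigma)^2$. By Parseval's identity,
$$\sum_\nu\frac{\mathbb P_\chi(\nu)^2}{\mathbb P_{\mathrm{reg}}(\nu)}=\sum_\sigma\chi_\lambda(\sigma)^2\chi_\mu(\sigma)^2 .$$
The right-hand side is $P(1)$ for the four diagrams $\lambda,\lambda,\mu,\mu$. For them $q=O_L(1/n)$, and $c_1=\binom n2\chi(2)^2=O_L(1)$. Theorem 1.3 with $J=1$ gives $P(1)=e^{c_1}+O_L(1/n)$. Both $\mathbb P_\chi$ and $\mathbb P_{\mathrm{reg}}$ have total mass $1$, so the sum in Corollary 1.5 equals $P(1)-1$. $\square$
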